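# Global well-posedness of the nonlinear Schrödinger–inviscid Burgers system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the nonlinear Schrödinger–inviscid Burgers system has a unique global entropy solution for all data in $H^{1/2}(\mathbb R)\times L^2(\mathbb R)$, and that the solution depends continuously on the data. There is no smallness assumption and no sign condition on the coupling constants. This settles a problem posed by Amorim, Dias, Figueira and LeFloch. Our a priori estimate also removes the small-mass hypothesis from the global theory of the extended Schrödinger–Benjamin–Ono system, and the sign hypothesis from that of the Schrödinger–KdV system.

## 1. Introduction

We study Benney's system [3] for a complex short wave $u$ and a real long wave $v$:

$$
iu_t+u_{xx}=\alpha vu+\beta|u|^2u,\qquad v_t+f(v)_x=\gamma(|u|^2)_x,\qquad x\in\mathbb R,\ t\ge0. \tag{1}
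$$

Here $\alpha,\beta,\gamma\in\mathbb R$, and $f$ is a real polynomial of degree $p\in\{2,3,4\}$ with $f(0)=0$. The case $f(v)=v^2$ is the *nonlinear Schrödinger–inviscid Burgers system*.

### Previous results

- For a linear flux, see Tsutsumi–Hatano [21] and Bekiranov–Ogawa–Ponce [2].
- For nonlinear fluxes, Dias–Figueira–Oliveira [12] constructed smooth solutions locally in time.
- Dias–Figueira [10] proved existence of global weak solutions for $f=av^2-bv^3$ with $b>0$. This excludes the Burgers flux.
- Dias–Figueira–Frid [11] proved well-posedness for a modified system in which an additional function tames the coupling.
- Amorim–Dias–Figueira–LeFloch [1] proved linearized stability of a shock for the Burgers flux. They pose well-posedness as an open problem, and note that even "the existence of weak solutions to the Schrödinger–Burgers system remains an open problem".

To my knowledge both existence and uniqueness have remained open.

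### New results

Write $Q_T=(0,T)\times\mathbb R$, $\rho=|u|^2$ and $m=\|u_0\|_2$. For $g\in L^2(Q_T)$, an *entropy solution* of $v_t+f(v)_x=g$ is a function
$$v\in L^\infty_tL^2_x\cap L^p(Q_T)\cap C([0,T];L^1_{loc})$$
that satisfies Kruzhkov's inequalities
$$
\partial_t|v-k|+\partial_x\big(\operatorname{sgn}(v-k)(f(v)-f(k))\big)\le \operatorname{sgn}(v-k)\,g\qquad(k\in\mathbb R).
$$
A pair $(u,v)$ is an entropy solution of (1) if $u\in L^\infty_tH^{1/2}\cap C_tL^2$ solves the first equation in distributions and $v$ is an entropy solution with $g=\gamma\rho_x$. Theorem 2 shows that $\rho_x\in L^2(Q_T)$ automatically.

For $w\in L^1_{loc}(\mathbb R)$ put
$$
[w]=\sup\Big(\sum_j\Big|\int_{I_j}w\Big|^2\Big)^{1/2},
$$
where the supremum is over finite families of disjoint bounded intervals. This is Wiener's 2-variation of a primitive of $w$.

**Theorem 1.** *Let $(u_0,v_0)\in H^{1/2}\times L^2$ and $T>0$.*

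*(a) System (1) has exactly one entropy solution on $[0,T]$ with these data. It belongs to $C([0,T];H^{1/2}\times L^2)$, conserves $\|u\|_2$, and satisfies*
$$
\|u(t)\|_{\dot H^{1/2}}+\|v(t)\|_2\le Ce^{C(1+m)^4t}\big(\|u_0\|_{\dot H^{1/2}}+\|v_0\|_2\big),\qquad C=C(\alpha,\beta,\gamma). \tag{2}
$$

*(b) The solution map is continuous from $H^{1/2}\times L^2$ to $C([0,T];H^{1/2}\times L^2)$.*

*(c) For two solutions with data of norm at most $K$, let $d(t)=\|u(t)-\tilde u(t)\|_2+[v(t)-\tilde v(t)]$. If $d(0)\le1$, then $\sup_{[0,T]}d\le Cd(0)^\theta$, where $C,\theta>0$ depend only on $K$, $T$ and the system.*

*(d) If $p=2$ and $u_0\in H^1$, then $u\in L^\infty(0,T;H^1)$.*

The bound (2) comes from a linear estimate. For a time interval $J$ put
$$
\mathcal E_J(u)=\sup_{t\in J}\|u(t)\|_{\dot H^{1/2}}+m^{-1}\|\rho_x\|_{L^2(J\times\mathbb R)},
$$
with $\mathcal E_J(0)=0$.

**Theorem 2.** *Let $V\in L^2(Q_T)$ be real, and let $u\in C([0,T];L^2)$ solve $iu_t+u_{xx}=Vu$ with $u(0)=u_0\in H^{1/2}$. Then $\|u(t)\|_2=m$, and with an absolute constant $C$,*
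$$
\mathcal E_{[0,T]}(u)\le C\big(\|u_0\|_{\dot H^{1/2}}+m\|V\|_{L^2(Q_T)}\big).
$$

This also applies to dispersive long waves. Below, $\mathcal H$ is the Hilbert transform.

**Theorem 3.** *(a) For all $\beta,\kappa\in\mathbb R$, the extended Schrödinger–Benjamin–Ono system*
$$iu_t+u_{xx}=vu+\beta|u|^2u,\qquad v_t-\mathcal Hv_{xx}=(|u|^2-\kappa v^2)_x$$
*is globally well-posed for all data in $H^1\times H^{1/2}$.*

*(b) For all $\alpha,\beta,\gamma\in\mathbb R$ and $s\ge1/2$, the Schrödinger–KdV system*
$$iu_t+u_{xx}=\alpha vu+\beta|u|^2u,\qquad v_t+v_{xxx}+vv_x=\gamma(|u|^2)_x$$
*is globally well-posed in $H^s\times H^s$.*

Dai and Forlano [9] proved (a) for small $\|u_0\|_2$ and left open whether smallness can be removed. Our proof uses the local theory of their preprint. Part (b) was known for $\alpha\gamma>0$ and $s>1/2$ (Wu [22]; see also [7, 8]).

### Method

We start from the idea of Wu [22] for Schrödinger–KdV. He uses bilinear smoothing estimates, and lengthens the time step by arranging that extra factors in the nonlinear estimates are controlled by the conserved mass. A related use of the mass appears in [6]. Theorem 2 carries this idea as far as possible: our time step depends on the mass alone.

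For uniqueness, the bilinear estimate requires $v-\tilde v$ in $H^{-1/2}$. An infinitesimal shift of a shock produces a Dirac mass, which just fails to lie in that space. We show that the entropy flow is a contraction for $[\,\cdot\,]$. Passing from either norm to the other costs the square root of a logarithm. The total loss is one logarithm, which an argument of Yudovich type [23] can absorb.

We write $\Delta=\partial_x^2$ and $\mathcal DF=\int_0^te^{i(t-s)\Delta}F(s)\,ds$. We use the standard Strichartz estimates freely and suppress factors of $2\pi$.

## 2. Proof of Theorem 2

On any time interval $J$,
$$\|Vu\|_{L^{4/3}_tL^1_x}\le|J|^{1/4}\|V\|_{L^2}\|u\|_{L^\infty_tL^2_x}.$$
By the Strichartz estimates, $u$ is therefore unique and depends continuously, in $C_tL^2$, on $(u_0,V)\in L^2\times L^2(Q_T)$. By lower semicontinuity we may assume that $V\in C_c^\infty$ and that $u_0\neq0$ is Schwartz. Then $u$ is smooth in time with Schwartz values. Put
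$$A=\|V\|_{L^2(Q_T)},\qquad B=\|\rho_x\|_{L^2(Q_T)},\qquad X=\sup_t\|u(t)\|_{\dot H^{1/2}}.$$
At each time,
$$
\|u\|_4^4\lesssim m^2X^2,\qquad \|u\|_8^4=\|\rho^2\|_2\lesssim m^2\|\rho_x\|_2. \tag{3}
$$
The first bound follows from $\dot H^{1/4}\subset L^4$. The second follows from $\|\rho\|_\infty^{3/2}\lesssim m\|\rho_x\|_2$.

**Step 1: the interaction Morawetz identity** (Planchon–Vega [20], Colliander–Grillakis–Tzirakis [5]). Let $j=2\operatorname{Im}(\bar uu_x)$ and $\phi=\int_{-\infty}^x\rho$, so $0\le\phi\le m^2$. We have
$$
\phi_t=-j,\qquad j_t=(\rho_{xx}-4|u_x|^2)_x-2V_x\rho,\qquad 4\rho|u_x|^2=\rho_x^2+j^2.
$$
Hence
$$
\frac d{dt}\int\phi j=2\int\rho_x^2+2\int V(\rho^2+\phi\rho_x). \tag{4}
$$
Let $M$ be the Hardy–Littlewood maximal operator. Then $|\phi(x+h)-\phi(x)|\le\min(m^2,2|h|M\rho(x))$. The difference-quotient formula for the $\dot H^{1/2}$ norm and (3) give
$$
\|\phi u\|_{\dot H^{1/2}}^2\lesssim m^4X^2+m^2\int\rho\,M\rho\lesssim m^4X^2.
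$$
Thus $|\int\phi j|\lesssim m^2X^2$. Integrating (4) and using (3) yields $B^2\lesssim m^2X^2+m^2AB$, so
$$
B\lesssim mX+m^2A. \tag{5}
$$

**Step 2: the growth of $X$.** Let $\sigma(\xi,\xi')=(|\xi|-|\xi'|)/(\xi-\xi')\in[-1,1]$. For a real function $h$ on $[-1,1]$ define
$$
R_h(t,\eta)=\eta\int h(\sigma(\xi,\xi-\eta))\,\hat u(\xi)\overline{\hat u(\xi-\eta)}\,d\xi.
$$
Then $R_1=\eta\hat\rho$. Since $V$ is real, symmetrization gives
$$\frac d{dt}\int|\xi||\hat u|^2=i\int\hat V(-\eta)R_{\rm id}(\eta)\,d\eta.$$
Therefore
$$
X^2\le\|u_0\|_{\dot H^{1/2}}^2+CA\|R_{\rm id}\|_{L^2_{t,\eta}}. \tag{6}
$$

We compare $R_{\rm id}$ with $R_1$ by a quartic normal form correction; see [14] for related corrections. Fix $h(\sigma)=\sqrt{2-\sigma^2}$. Then
$$
2-\sigma\sigma'-h(\sigma)h(\sigma')=(\sigma-\sigma')^2\Psi(\sigma,\sigma'),\qquad
\Psi=\frac12+\frac12\Big(\frac{\sigma+\sigma'}{h(\sigma)+h(\sigma')}\Big)^2,
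$$
and $\Psi$ is smooth near $[-1,1]^2$. On the hyperplane $\Gamma=\{\xi_1-\xi_2=\xi_3-\xi_4\}$ write
$$\eta=\xi_1-\xi_2,\qquad \zeta=\xi_1-\xi_3,\qquad \sigma=\sigma(\xi_1,\xi_2),\qquad \sigma'=\sigma(\xi_3,\xi_4),$$
and define
$$
k=\frac\eta\zeta(\sigma-\sigma')^2\Psi(\sigma,\sigma'),\qquad
\Lambda(f_1,\dots,f_4)=\int_\Gamma k\,\hat f_1(\xi_1)\overline{\hat f_2(\xi_2)}\,\overline{\hat f_3(\xi_3)}\hat f_4(\xi_4).
$$
Since $\xi_1^2-\xi_2^2-\xi_3^2+\xi_4^2=2\eta\zeta$ on $\Gamma$,
$$
\frac d{dt}\Lambda(u,u,u,u)=-2i\int\big(2|R_1|^2-|R_{\rm id}|^2-|R_h|^2\big)d\eta+\mathcal R. \tag{7}
$$
Here $\mathcal R$ is the sum of the four terms in which one argument of $\Lambda$ is replaced by $-iVu$.

**Step 3: boundedness of $\Lambda$.** We claim that
$$
|\Lambda(f_1,\dots,f_4)|\lesssim\prod_j\|f_j\|_{r_j}\qquad\Big(1<r_j<\infty,\ \sum_j r_j^{-1}=1\Big). \tag{8}
$$
Call a symbol *standard* if it is homogeneous of degree zero and smooth away from the origin. A trilinear Fourier multiplier maps $L^{q_1}\times L^{q_2}\times L^{q_3}$ to $L^q$, for $1<q_j,q<\infty$ and $1/q=\sum1/q_j$, in each of two cases:

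- its symbol is standard on $\mathbb R^3$ (the Coifman–Meyer theorem);
- its symbol is $k_1(a_1,a_2)k_2(a_2,a_3)$ with $k_1,k_2$ standard on $\mathbb R^2$ (Muscalu [18]).

The Riesz projections are bounded on $L^{r_j}$, so we may fix the sign of each $\xi_j$. Each of the pairs $(\xi_1,\xi_2)$ and $(\xi_3,\xi_4)$ is then positive, negative, or of mixed sign. For the first pair these cases give $\sigma=1$, $\sigma=-1$ and $\sigma=(\xi_1+\xi_2)/|\eta|$, and likewise for the second.

*Both pairs positive, or both negative.* Then $k=0$.

*One positive and one negative.* Then $k=2\eta/\zeta$ and $|\zeta|=\frac12\sum|\xi_j|$. So on this closed cone $k$ is the restriction of a standard symbol.

*Both mixed.* Then $|\eta|=\frac12\sum|\xi_j|$ and $\sigma-\sigma'=2\zeta/|\eta|$. So $k=2\operatorname{sgn}(\eta)(\sigma-\sigma')\Psi$ is again the restriction of a standard symbol.

*Exactly one mixed.* Up to sign, $k$ is invariant under exchanging the pairs, reflecting all frequencies, and reversing the order in both pairs. We may thus assume $\xi_1,\xi_2,\xi_3>0>\xi_4$. With $(a_1,a_2,a_3)=(\xi_2,-\xi_4,\xi_3)$ we have $\xi_1=a_1+a_2+a_3$ and
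$$
k=\frac{a_2}{a_1+a_2}\cdot\frac{4a_2}{a_2+a_3}\Psi\Big(1,\frac{a_3-a_2}{a_2+a_3}\Big).
$$
Both factors extend from the closed positive quadrant to standard symbols, so Muscalu's theorem applies. This proves (8).

**Step 4: conclusion.** By (8) and (3),
$$
|\Lambda(u,u,u,u)|\lesssim m^2X^2,\qquad
|\mathcal R|\lesssim\|Vu\|_{8/5}\|u\|_8^3\lesssim m^2\|V\|_2\|\rho_x\|_2.
$$
Integrating (7) and using (5), we get
$$\|R_{\rm id}\|_{L^2}^2\lesssim B^2+m^2X^2+m^2AB\lesssim(mX+m^2A)^2.$$
Now (6) gives $X\lesssim\|u_0\|_{\dot H^{1/2}}+mA$, and (5) completes the proof. ∎

## 3. The balance law

**Proposition 4.** *Let $\|v_0\|_2+\|g\|_{L^2(Q_T)}\le K$. Then $v_t+f(v)_x=g$, $v(0)=v_0$, has a unique entropy solution $v=\mathcal S(v_0,g)$. The map $\mathcal S:L^2\times L^2(Q_T)\to C_tL^2$ is continuous, and*
$$
\|v(t)\|_2\le\|v_0\|_2+\int_0^t\|g\|_2, \tag{9}
$$
$$
\|v\|_{L^{p+2}(Q_T)}+\|v_t\|_{L^2_tH^{-7/4}}\le C(K,T). \tag{10}
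$$
*Any two such solutions satisfy*
$$
[v(t)-\tilde v(t)]\le[v_0-\tilde v_0]+\int_0^t[g-\tilde g]. \tag{11}
$$

**Proof.** *Step 1: smooth data.* Let $v_0,g\in C_c^\infty$. Kruzhkov's solution [16] is bounded, compactly supported in $x$, and is the limit in $C_tL^1_{loc}$ of the viscous approximations. For convex $e\in C^1$ and $q(v)=\int_0^ve'f'$, it satisfies
$$
e(v)_t+q(v)_x=e'(v)g-\mu\quad\text{with a measure }\mu\ge0. \tag{12}
$$
The choice $e=v^2$ gives (9).

The gain of integrability in (10) is of the type found in [17]. Take $e=\frac12v_\pm^2$; then $\mu$ has mass at most $C(K,T)$. Let $E(x)=\exp(-x)1_{x>0}$ and $w=E*v$. This function is Lipschitz, with
$$|w|\le\|v\|_2,\qquad w_x=v-w,\qquad w_t=-f(v)+E*(f(v)+g).$$
Testing (12) with $w$ gives
$$
\iint(vq-fe)=\int we\,dx\Big|_0^T+\iint w\,d\mu+\iint\big(wq-we'g-e\,E*(f+g)\big).
$$
Since $\|E*(f(v)+g)\|_\infty\lesssim\|v\|_2+\|v\|_p^p+\|g\|_2$, the right side has modulus at most $C(1+\iint|v|^{p+1})$. If $c$ is the leading coefficient of $f$, then
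$$
vq-fe=c\Big(\frac p{p+1}-\frac12\Big)v^{p+2}1_{\pm v>0}+O(v^2+|v|^{p+1}).
$$
Using both signs and $|v|^{p+1}\le\varepsilon|v|^{p+2}+C_\varepsilon v^2$, we obtain the $L^{p+2}$ bound.

Since $p\le4$, we have $\|v\|_p^p\le\|v\|_2^2+\|v\|_2\|v\|_{p+2}^{(p+2)/2}$. So $f(v)$ is bounded in $L^2_t(L^1+L^2)\subset L^2_tH^{-3/4}$. This proves (10).

*Step 2: comparison.* Let $v$ be any entropy solution, and let $\tilde v$ be as in Step 1. Kruzhkov's doubling of variables gives
$$
\partial_t|v-\tilde v|+\partial_x\big(\operatorname{sgn}(v-\tilde v)(f(v)-f(\tilde v))\big)\le|g-\tilde g|.
$$
Boundedness of $v$ is not needed. Indeed $f(v)\in L^1_{loc}$, and $k\mapsto\operatorname{sgn}(v-k)(f(v)-f(k))$ is Lipschitz on bounded sets, uniformly in $v$. Testing with a cutoff at scale $R\ge1$ gives
$$
\sup_t\|v-\tilde v\|_{L^1(-R,R)}\le CR^{1/2}\big(\|v_0-\tilde v_0\|_2+\|g-\tilde g\|_{L^2}\big)+CR^{-1/2}. \tag{13}
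$$
Here $C$ depends only on $f$, $T$ and the $L^2\cap L^p(Q_T)$ norms of $v$ and $\tilde v$.

*Step 3: general data.* Let $(v_{0,n},g_n)$ be $C_c^\infty$ data converging to $(v_0,g)$. By (13), the solutions $v_n$ are Cauchy in $C_tL^1_{loc}$. Apply (12) with $e=(|v|-\lambda)_+^2$, and then with $e=v^2$ and a spatial cutoff:
$$
\|(|v_n(t)|-\lambda)_+\|_2\le\|(|v_{0,n}|-\lambda)_+\|_2+T^{1/2}\|g_n1_{|v_n|>\lambda}\|_{L^2},
$$
$$
\int_{|x|>2R}v_n(t)^2\le\int_{|x|>R}v_{0,n}^2+C\|g_n1_{|x|>R}\|_{L^2}+C/R.
$$
The set $\{|v_n|>\lambda\}$ has measure $O(\lambda^{-2})$. Thus both right sides tend to zero as $\lambda,R\to\infty$, uniformly in $n$. Hence $v_n$ converges in $C_tL^2$, and by (10) also in $L^p(Q_T)$.

The limit satisfies (9) and (10). It satisfies the entropy inequalities for $e=((v-k)^2+\varepsilon^2)^{1/2}$, and hence Kruzhkov's inequalities. By (13), every entropy solution with these data equals this limit. A diagonal argument gives the continuity of $\mathcal S$.

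*Step 4: contraction.* The functional $[\,\cdot\,]$ is convex, translation invariant and lower semicontinuous in $L^1_{loc}$. It does not increase under mollification or under multiplication by the indicator of an interval. It therefore suffices to prove (11) for $C_c^\infty$ data and for the smooth solutions with viscosity $\varepsilon>0$.

For these solutions, $z=\int_{-\infty}^x(v-\tilde v)$ satisfies
$$
z_t+az_x=\varepsilon z_{xx}+H,\qquad a=\int_0^1f'(\tilde v+\theta(v-\tilde v))\,d\theta,\qquad H=\int_{-\infty}^x(g-\tilde g),
$$
with $a$ bounded and Lipschitz. Fix $t$ and a Brownian motion $\mathsf B$, and solve
$$Y_s(x)=x-\int_0^sa(t-r,Y_r(x))\,dr+\sqrt{2\varepsilon}\,\mathsf B_s.$$
Itô's formula gives
$$
z(t,x)=\mathbb E\Big(z(0,Y_t(x))+\int_0^tH(t-s,Y_s(x))\,ds\Big).
$$
For each Brownian path, $x\mapsto Y_s(x)$ is increasing, by uniqueness for ordinary differential equations. Composition with an increasing map does not increase 2-variation. Minkowski's inequality now gives (11). ∎

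**Lemma 5.** *For real $w\in L^2$ and $h\in H^1$, and every integer $L\ge1$,*
$$
\|w\|_{H^{-1/2}}\lesssim L^{1/2}[w]+2^{-L/2}\|w\|_2,\qquad
[h_x]\lesssim L^{1/2}\|h\|_{H^{1/2}}+2^{-L/2}\|h\|_{H^1}.
$$

**Proof.** Averaging over the partitions of $\mathbb R$ into intervals of length $\ell$ gives
$$\int\Big|\int_x^{x+\ell}w\Big|^2dx\le\ell[w]^2.$$
With $\ell=2^{-j}$, Plancherel's theorem yields $2^{-j}\int_{|\xi|\le2^j}|\hat w|^2\lesssim[w]^2$. Summing over $0\le j\le L$, and using the $L^2$ norm for $|\xi|>2^L$, proves the first bound.

For real $a,b$ we have $|a-b|^2\le2\big|a|a|-b|b|\big|$. Hence $|\int_Ih_x|^2\le4\int_I|hh_x|$, and so $[h_x]^2\le4\|h\|_2\|h_x\|_2$. The inhomogeneous Littlewood–Paley pieces of $h$ thus satisfy $[\partial_xh_j]\lesssim2^{j/2}\|h_j\|_2$. Now apply Cauchy–Schwarz separately to the sums over $j\le L$ and $j>L$. ∎

## 4. The Schrödinger equation

Let $\|u\|_{X^{s,b}}=\|\langle\xi\rangle^s\langle\tau+\xi^2\rangle^b\hat u\|_{L^2}$. Fix $b=17/32$ and $b'=7/16$. Let $X_T\subset C_tH^{1/2}\cap L^4_tL^\infty_x$ be the restriction of $X^{1/2,b}$ to $[0,T]$. We use the following estimates from [22, Lemmas 2.1–2.3]:
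$$
\|u\|_{L^q_{t,x}}\lesssim\|u\|_{X^{0,\theta}},\qquad 2\le q\le6,\quad \theta>\tfrac32\big(\tfrac12-\tfrac1q\big), \tag{14}
$$
$$
\big\||\partial_x|^r(u\bar w)\big\|_{L^2_{t,x}}\lesssim\|u\|_{X^{0,b}}\|w\|_{X^{0,\theta}},\qquad 0\le r\le\tfrac12,\quad \theta>\tfrac14+\tfrac r2. \tag{15}
$$
For free waves, the case $r=1/2$ is due to Ozawa–Tsutsumi [19]. These estimates imply
$$
\|u\bar w\|_{L^2_tH^1}\lesssim\|u\|_{X^{1/2,b}}\|w\|_{X^{1/2,b}},\qquad
\|u_1\bar u_2u_3\|_{X^{1/2,0}}\lesssim\prod_j\|u_j\|_{X^{1/2,b}}. \tag{16}
$$
For $T\le1$ we also have the standard linear estimate [13]
$$
\|e^{it\Delta}\varphi+\mathcal DF\|_{X_T}\lesssim\|\varphi\|_{H^{1/2}}+T^{1/32}\|F\|_{X^{1/2,-b'}}. \tag{17}
$$

Let $\mathcal V_T$ be the Hilbert space of real $v\in L^2(Q_T)$ with $v_t\in L^2_tH^{-7/4}$, and let $\mathcal V$ be the corresponding space on $\mathbb R^2$. Reflection and cutoff in time give a bounded linear extension $\mathcal V_T\to\mathcal V$.

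**Lemma 6.** *For $1/2\le s\le9/16$,*
$$\|vu\|_{X^{s,-b'}}\lesssim\|v\|_{\mathcal V}\|u\|_{X^{s,b}}.$$
*If $v_n\rightharpoonup0$ in $\mathcal V$ and $u\in X^{1/2,b}$, then $v_nu\to0$ in $X^{1/2,-b'}$.*

**Proof.** Pair $\langle\partial_x\rangle^s(vu)$ with $z\in X^{0,b'}$, and replace all Fourier transforms by their moduli. Denote the frequencies of $u,v,z$ by $(\tau_1,\xi_1)$, $(\tau_2,\eta)$ and $(\tau,\xi)=(\tau_1+\tau_2,\xi_1+\eta)$.

If $|\eta|\le4\langle\xi_1\rangle$, then $\langle\xi\rangle\lesssim\langle\xi_1\rangle$. Put $v$ in $L^2$ and the other two factors in $L^4$, using (14).

Otherwise $|\xi^2-\xi_1^2|\ge\eta^2/2$. With $\mu=\tau+\xi^2$ and $\mu_1=\tau_1+\xi_1^2$, we get $\eta^2\lesssim|\mu|+|\mu_1|+|\tau_2|$. Hence
$$
\langle\xi\rangle^s\lesssim|\mu|^{9/32}+|\mu_1|^{9/32}+|\tau_2|\langle\eta\rangle^{-7/4}|\eta|^{5/16}.
$$

- For the first term, use $v\in L^2$, $u\in X^{1/2,b}\subset L^{10}$, and $X^{0,5/32}\subset L^{5/2}$ for the weighted $z$.
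- For the second, use $v\in L^2$, $z\in L^4$, and $X^{1/2,1/4}\subset L^4_tH^{1/2}\subset L^4$ for the weighted $u$.
- For the third, use $v_t\in L^2_tH^{-7/4}$ and (15) with $r=5/16$. This is allowed because $b'>13/32$.

For the last assertion we may assume $u\in C_c^\infty(\mathbb R^2)$, by density. Then $v_nu$ is bounded in $L^2$, its time derivative is bounded in $L^2_tH^{-7/4}$, and its Fourier transform tends to zero pointwise and boundedly. Hence $v_nu\to0$ in $L^2_tH^{-1}\subset X^{-1,-b'}$. Interpolate with the bound in $X^{9/16,-b'}$. ∎

**Proposition 7.** *For $u_0\in H^{1/2}$ and $v\in\mathcal V_T$, the first equation of (1) has a unique solution $u=\mathcal U(u_0,v)$ in $L^\infty_tH^{1/2}\cap C_tL^2$. The map $\mathcal U$ sends bounded sets to bounded subsets of $X_T$. If $u_{0,n}\to u_0$ in $H^{1/2}$ and $v_n\rightharpoonup v$ in $\mathcal V_T$, then $\mathcal U(u_{0,n},v_n)\to\mathcal U(u_0,v)$ in $X_T$.*

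**Proof.** Uniqueness follows from the $L^{4/3}_tL^1_x$ estimate at the start of Section 2, since $v,|u|^2\in L^2(Q_T)$. Lemma 6, (16) and (17) give a local solution by contraction. Its lifespan depends only on $\|u_0\|_{H^{1/2}}$ and the norm of the extension of $v$.

Apply Theorem 2 on $J=[t_0,t_1]$ with $V=\alpha v+\beta\rho$. By (3), $\|\rho\|_{L^2(J\times\mathbb R)}\lesssim m|J|^{1/2}\mathcal E_J(u)$. This contribution can be absorbed, giving
$$
\mathcal E_J(u)\le C\big(\|u(t_0)\|_{\dot H^{1/2}}+m\|v\|_{L^2(J\times\mathbb R)}\big)
\quad\text{if }|J|\le\delta:=c(1+m)^{-4}. \tag{18}
$$
So the solution extends to $[0,T]$, with the stated bounds.

For the convergence, write $v_nu_n-vu=(v_n-v)u+v_n(u_n-u)$. The first term tends to zero in $X^{1/2,-b'}$ by Lemma 6. The second term and the cubic difference are absorbed by (17) on intervals of a fixed small length. Finitely many overlapping such intervals cover $[0,T]$. ∎

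The next estimate must hold with no logarithmic loss in the frequency of $W$.

**Lemma 8.** *Let $T\le1$, $\|u\|_{X_T},\|w\|_{X_T}\le1$ and $W\in L^2(Q_T)$. Then $z=\mathcal D(Wu)$ satisfies*
$$
\|z\|_{L^\infty_tL^2_x}+\|z\|_{L^4_tL^\infty_x}+\|z\bar w\|_{L^2_tH^{1/2}}\lesssim\|W\|_{L^2_tH^{-1/2}}.
$$

**Proof.** Since $b>1/2$, we can write $u=\int e^{it\mu}e^{it\Delta}\varphi_\mu\,d\mu$ with $\int\|\varphi_\mu\|_{H^{1/2}}d\mu\lesssim1$, and likewise for $w$. The factors $e^{it\mu}$ do not affect the estimate. So assume $u=e^{it\Delta}\varphi$ and $w=e^{it\Delta}\psi$.

For an interval $I\subset[0,T]$ write $\|W\|_I=\|W\|_{L^2(I;H^{-1/2})}$. By (15) and duality,
$$
\Big\|\int_Ie^{-is\Delta}(Wu)\,ds\Big\|_2\lesssim\|W\|_I\|\varphi\|_2. \tag{19}
$$
This bounds the first norm. The second follows from (19), the Strichartz estimate and the Christ–Kiselev lemma [4], which permits the restriction to $s<t$ because $2<4$.

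For the third norm, take $Z\in L^2(Q_T)$ and consider
$$
\Theta=\iint_{0<s<t<T}\big\langle e^{i(t-s)\Delta}(Wu)(s),(Zw)(t)\big\rangle\,ds\,dt.
$$
Suppose $\|\varphi\|_2=\|\psi\|_2=1$, with both Fourier transforms supported in $|\xi|\le K=2^n$, $n\ge0$. We claim that
$$
|\Theta|\lesssim(1+n)\|W\|_{[0,T]}\|Z\|_{[0,T]}. \tag{20}
$$
This suffices: decompose general $\varphi,\psi\in H^{1/2}$ dyadically and use $\sum_{j,k\ge0}(1+j+k)2^{-(j+k)/2}<\infty$.

Bisect $[0,T]$ through $2n$ generations. The triangle $\{s<t\}$ splits into $2n$ generations of rectangles, together with triangles over intervals $I$ of length at most $K^{-2}$. By (19) and Cauchy–Schwarz, each generation of rectangles contributes $O(\|W\|_{[0,T]}\|Z\|_{[0,T]})$. It remains to bound the triangle over $I$ by $C\|W\|_I\|Z\|_I$.

Let $W_{lo}$ be the part of $W$ with $|\xi|<4K$. Bernstein's inequality gives
$$\|W_{lo}u\|_{L^1(I;L^2)}\lesssim|I|^{1/2}K\|W\|_I\le\|W\|_I.$$
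Together with (19) for $Zw$, this handles $W_{lo}$. The term $Z_{lo}$ is symmetric.

Split the remaining parts into dyadic pieces $W_N,Z_{N'}$ with $N,N'\ge4K$. The products $W_Nu$ and $Z_{N'}w$ have frequencies comparable to $N$ and $N'$, so only $N\sim N'$ contributes. Also
$$\|u\|_{L^2_xL^\infty_I}\le\|\varphi\|_2+\int_I\|u_t\|_2\,dt\le2,$$
and likewise for $w$. The inhomogeneous smoothing estimate of Kenig–Ponce–Vega [15] states that $\|\partial_x\mathcal DF\|_{L^\infty_xL^2_t}\lesssim\|F\|_{L^1_xL^2_t}$. It bounds the remaining contribution by
$$
\sum_{N\sim N'}N^{-1}\|W_Nu\|_{L^1_xL^2_I}\|Z_{N'}w\|_{L^1_xL^2_I}
\lesssim\sum_{N\sim N'}N^{-1}\|W_N\|_{L^2(I\times\mathbb R)}\|Z_{N'}\|_{L^2(I\times\mathbb R)}
\lesssim\|W\|_I\|Z\|_I.
$$
This proves (20). ∎

## 5. Proof of Theorem 1

By Theorem 2 and Propositions 4 and 7, entropy solutions of (1) are exactly the pairs in $X_T\times\mathcal V_T$ satisfying
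$$u=\mathcal U(u_0,v),\qquad v=\mathcal S(v_0,\gamma\rho_x).$$
In particular, they are continuous in time with values in $H^{1/2}\times L^2$.

### The a priori bound

For $v\in\mathcal V_\delta\cap L^\infty_tL^2_x$ define
$$\Phi(v)=\mathcal S\big(v_0,\gamma\partial_x|\mathcal U(u_0,v)|^2\big).$$
By (9) and (18),
$$
\|\Phi(v)\|_{L^\infty_tL^2_x}\le\|v_0\|_2+Cm\delta^{1/2}\|u_0\|_{\dot H^{1/2}}+Cm^2\delta\|v\|_{L^\infty_tL^2_x}.
$$
After decreasing $c=c(\alpha,\beta,\gamma)$ in (18), this becomes
$$
\|\Phi(v)\|_{L^\infty_tL^2_x}\le E_0+\tfrac12\|v\|_{L^\infty_tL^2_x},\qquad E_0=\|u_0\|_{\dot H^{1/2}}+\|v_0\|_2. \tag{21}
$$
Thus every solution satisfies $\|v(t)\|_2\le2E_0$ on $[0,\delta]$, and by (18) also $\|u(t)\|_{\dot H^{1/2}}\le CE_0$. Since $\delta$ depends only on the conserved mass, iteration gives (2).

By (18), (10) and Proposition 7, bounded sets of data give bounded sets of solutions in $X_T\times\mathcal V_T$.

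### Existence

Let
$$\mathcal K=\{v\in\mathcal V_\delta:\ \|v\|_{L^\infty_tL^2_x}\le2E_0,\ \|v_t\|_{L^2_tH^{-7/4}}\le R\}.$$
For $v\in\mathcal K$, estimate (18) bounds the source $\gamma\rho_x$ in $L^2(Q_\delta)$ independently of $R$. So (10) and (21) give $\Phi(\mathcal K)\subset\mathcal K$ for large $R$.

The set $\mathcal K$ is nonempty and convex, and it is compact and metrizable in the weak topology. If $v_n\rightharpoonup v$ in $\mathcal K$, the sources converge strongly in $L^2$, by Proposition 7 and (16). Hence $\Phi(v_n)\to\Phi(v)$ in $C_tL^2$, and therefore weakly in $\mathcal V_\delta$.

The Schauder–Tychonoff theorem gives a fixed point. Repeating the construction with the same $\delta$ gives a solution for all time.

### Uniqueness and part (c)

Take two solutions with data of norm at most $K$ and with $d(0)<\infty$. Constants may now depend on $K$ and $T$. Put
$$z=u-\tilde u,\qquad W=v-\tilde v,\qquad P(t)=\|W(t)\|_{H^{-1/2}},\qquad r(t)=\|\rho(t)-\tilde\rho(t)\|_{H^{1/2}}.$$
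Then
$$
z=-i\alpha\mathcal D(W\tilde u)+z_1,\qquad z_1=e^{it\Delta}z(0)-i\mathcal DF,
$$
where $|F|\lesssim(|v|+|u|^2+|\tilde u|^2)|z|$. On $[0,t]$ we therefore have $\|F\|_{L^1_tL^2_x}\le Ct^{3/4}\|z\|_{L^4_tL^\infty_x}$. For $t\le t_1(K,T)$, Lemma 8 and the Strichartz estimates give
$$
\|z\|_{L^\infty_tL^2_x\cap L^4_tL^\infty_x}+\|F\|_{L^1_tL^2_x}\le C\big(d(0)+\|P\|_{L^2(0,t)}\big).
$$
Next, $\rho-\tilde\rho=\operatorname{Re}(z\bar w)$ with $w=u+\tilde u$. Lemma 8 controls $\mathcal D(W\tilde u)\bar w$. By (15) and Minkowski's inequality,
$$\|z_1\bar w\|_{L^2_tH^{1/2}}\le C\big(\|z(0)\|_2+\|F\|_{L^1_tL^2_x}\big).$$
Consequently
$$
\|z(t)\|_2^2+\int_0^tr^2\le C\Big(d(0)^2+\int_0^tP^2\Big)\qquad(0\le t\le t_1). \tag{22}
$$

Let $\varepsilon_L=d(0)+2^{-L/2}$. We know that $\rho-\tilde\rho$ is bounded in $L^2_tH^1$ and $W$ in $L^\infty_tL^2_x$. So (11) and Lemma 5 give
$$
[W(t)]\le C\varepsilon_L+CL^{1/2}\int_0^tr,\qquad
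P(t)\le CL^{1/2}\varepsilon_L+CL\int_0^tr. \tag{23}
$$

For $t_0\le t_1$ and $\lambda>0$, set $\|P\|_\lambda^2=\int_0^{t_0}e^{-2\lambda t}P^2\,dt$. The weight $e^{-2\lambda t}1_{[0,t_0]}$ is an average of indicators $1_{[0,s]}$, $s\le t_0$, with respect to a probability measure. Hence (22) implies
$$\|r\|_\lambda\le C(d(0)+\|P\|_\lambda).$$
Young's inequality gives $\|\int_0^tr\|_\lambda\le\lambda^{-1}\|r\|_\lambda$. By (23),
$$
\|P\|_\lambda\le CL^{1/2}\varepsilon_L+\frac{C_1L}\lambda\big(d(0)+\|P\|_\lambda\big),
$$
with constants independent of $L$, $\lambda$ and $t_0$.

Choose $\lambda=2C_1L$. Then $\|P\|_\lambda\le CL^{1/2}\varepsilon_L$. Fix $t_0$ so small that $e^{2C_1t_0}\le2^{1/8}$. Returning to (22) and (23), we find
$$
\sup_{[0,t_0]}d\le CL2^{L/8}\varepsilon_L\le C2^{L/4}\big(d(0)+2^{-L/2}\big)\qquad\text{for every }L\ge1.
$$
Optimizing in $L$ gives $\sup_{[0,t_0]}d\le C(d(0)+d(0)^{1/2})$. Finitely many iterations prove (c). The case $d(0)=0$ is uniqueness, which completes (a).

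### Part (b)

Let the data converge. Every subsequence of the solutions has a further subsequence with $v_n\rightharpoonup v$ in $\mathcal V_T$. By Proposition 7, $u_n\to u=\mathcal U(u_0,v)$ in $X_T$. By (16) and Proposition 4, $v_n\to\mathcal S(v_0,\gamma\rho_x)$ in $C_tL^2$. Thus $(u,v)$ is the unique solution with the limiting data, and the whole sequence converges.

### Part (d)

If $p=2$, then (10) gives $f(v)\in L^2(Q_T)$, so $v_t\in L^2_tH^{-1}$. Extend and mollify $v$ to obtain smooth $v_n\to v$ in $\mathcal V_T$, with $v_n$ bounded in $L^\infty_tL^2_x$ and $\partial_tv_n$ bounded in $L^2_tH^{-1}$.

The functions $u_n=\mathcal U(u_0,v_n)$ are the usual $H^1$ solutions with a smooth potential. They satisfy
$$
\frac d{dt}\int\Big(|\partial_xu_n|^2+\alpha v_n\rho_n+\frac\beta2\rho_n^2\Big)=\alpha\int\rho_n\,\partial_tv_n.
$$
By Proposition 7 and (16), $\rho_n$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^1$. So $u_n$ is bounded in $L^\infty_tH^1$, and the bound passes to $u$. ∎

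## 6. Proof of Theorem 3

The proof of (2) used the long-wave equation only through (9). We check that (9) holds for solutions of both dispersive systems in $C_t(H^{1/2}\times H^{1/2})$. The source $g$ lies in $L^2(Q_T)$ by Theorem 2.

Pair the equation for $v$ with $\chi(-i\partial_x/N)v$, where $\chi$ is a smooth even cutoff equal to $1$ near $0$. The dispersive term vanishes. After symmetrization, the cubic term has symbol a constant times $\sum_j\xi_j\chi(\xi_j/N)$ on $\xi_1+\xi_2+\xi_3=0$. This symbol tends to zero pointwise and is uniformly $O(\min_j|\xi_j|)$. A dyadic decomposition gives
$$
\int_{\xi_1+\xi_2+\xi_3=0}\min_j|\xi_j|\prod_j|\hat v(\xi_j)|
\lesssim\sum_{N_3\lesssim N_1\sim N_2}N_3^{3/2}\prod_j\|v_{N_j}\|_2\lesssim\|v\|_{\dot H^{1/2}}^3.
$$
Dominated convergence yields $\frac d{dt}\|v\|_2^2=2\int vg$. So (9), and hence (2), holds.

**(a)** By [9, Theorem 1.1], the system is locally well-posed in $H^1\times H^{1/2}$, with a lifespan depending only on the norm of the data. These solutions conserve the energy [9]
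$$
\|u_x\|_2^2+\frac12\|v\|_{\dot H^{1/2}}^2+\int\Big(v\rho+\frac\beta2\rho^2-\frac\kappa3v^3\Big).
$$
On bounded time intervals, (2) controls $\int v\rho$ and $\int\rho^2$. It also gives
$$\Big|\int v^3\Big|\lesssim\|v\|_2^2\|v\|_{\dot H^{1/2}}\le C\|v\|_{\dot H^{1/2}}.$$
Therefore the $H^1\times H^{1/2}$ norm stays bounded on bounded intervals, and the solution is global.

**(b)** Let $X^s$ and $Y^s$ be the Schrödinger and Airy Bourgain spaces with time exponent $\frac12+$. Let $X^s_-$ and $Y^s_-$ be those with exponent $-\frac12+$. By [22, Theorem 1.1], the system is locally well-posed in $H^s\times H^s$ and in $H^{1/2}\times L^2$. The latter result bounds the $X^{1/2}\times Y^0$ norm for a time depending only on the $H^{1/2}\times L^2$ norm.

Use [22, Lemmas 3.1–3.3] at regularity zero and [22, Lemma 3.4] at regularity $(\frac12,\frac12)$. Placing the additional derivatives on the factor of highest frequency gives
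$$
\|uv\|_{X^s_-}\lesssim\|u\|_{X^s}\|v\|_{Y^0}+\|u\|_{X^0}\|v\|_{Y^s},\qquad
\||u|^2u\|_{X^s_-}\lesssim\|u\|_{X^s}\|u\|_{X^0}^2,
$$
$$
\|(v^2)_x\|_{Y^s_-}\lesssim\|v\|_{Y^s}\|v\|_{Y^0},\qquad
\|(|u|^2)_x\|_{Y^s_-}\lesssim\|u\|_{X^s}\|u\|_{X^{1/2}}.
$$
These bounds are linear in the higher norms. So $H^s\times H^s$ regularity persists for a time depending only on the $H^{1/2}\times L^2$ norm. By (2), the solution is global.

For both systems, negative times follow from the symmetry $(u,v)(t,x)\mapsto(\bar u,v)(-t,-x)$. ∎
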